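\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\ot}{\otimes}
\newcommand{\lot}{\otimes^{\mathbf L}}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\s}{\mathfrak s}
\newcommand{\w}{\mathfrak w}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fP}{\mathfrak P}
\newcommand{\loc}{\rightsquigarrow}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
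\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Derived Equivalences of Enveloping Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finite dimensional Lie algebra over an algebraically closed field of characteristic zero is determined by the derived category of its modules. The proof combines a characteristic map, built from a trace, with a rigidity theorem for the action of a derived equivalence on generic finite dimensional modules.
\end{abstract}

\section{Introduction}

Bergman asked in \cite{be} whether a Lie algebra $\g$ can be recovered from the associative algebra $U(\g)$. In characteristic zero, positive answers have been published in dimension at most three \cite{ckl}, for solvable algebras of dimension four \cite{vsu}, for semisimple algebras (see \cite{po}), and, by Campos, Petersen, Robert-Nicoud and Wierstra, for nilpotent algebras \cite{cprw}. Tikaradze \cite{ti} considered the stronger question of whether $\g$ can be recovered from the bounded derived category of $\g$-modules alone. By reduction modulo large primes he answered it for a class of algebraic Lie algebras.

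The derived question has a difficulty of its own. A derived equivalence comes with no map between the algebras, and need not preserve modules even up to a shift. For example, the trivial $\mathfrak{sl}_2$-module $k$ is a spherical object. The twist it defines \cite{st} sends $k$ to $k[-2]$ and fixes the other finite dimensional simple modules. So the augmentation ideal, on which the nilpotent case is based, is not available.

In this paper we answer the derived question for all finite dimensional Lie algebras over an algebraically closed field of characteristic zero (Theorem \ref{main}):
$$D^b(U(\g))\simeq D^b(U(\g'))\quad\Longrightarrow\quad \g\cong\g'.$$

We start from an idea of Khalkhali and Rangipour \cite[Theorem 3.1 and Proposition 4.1]{kr}. The adjoint action converts the Hochschild theory of a Hopf algebra into Hopf algebra homology, and a suitably normalized trace gives a characteristic map which splits the Hopf theory off the theory of the underlying algebra. In Section 3 we build such a splitting, with coefficients, from the trace of an arbitrary finite dimensional simple module. It involves only the simple modules near the chosen one. Hence the retraction argument of \cite{cprw} can be run at a generic highest weight, away from the places where the equivalence misbehaves. Sections 4 and 5 describe the equivalence at such weights. There we use the known argument for tilting complexes over local rings \cite{rz,ye}, the expectation values of intertwiners of \cite{ev}, and the determinant formula of \cite{prv}. Section 6 completes the proof.

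Throughout, $k$ is algebraically closed of characteristic zero. Tilting complexes survive extension of scalars, and isomorphism of finite dimensional Lie algebras descends between algebraically closed fields. We therefore assume that $k$ is uncountable.

\section{Finite Dimensional Modules of a Lie Algebra}

Let $\g=\s\ltimes\fr$ be a Levi decomposition. Put
$$\m=[\g,\fr],\qquad \fa=\fr/\m,\qquad \fl=\g/\m=\s\oplus\fa .$$
The ideal $\m$ is nilpotent and kills every finite dimensional simple module. We write $U=U(\g)$, $M=\m U$, $A=U/M=U(\fl)$, and $Z$ for the centre of $A$.

Fix a triangular decomposition of $\fl$ with Cartan subalgebra $\ft$. We call $\lambda\in\ft^*$ dominant if its $\s$-component is dominant integral. The corresponding simple module is $S_\lambda$, with highest weight vector $s_\lambda$. The word \emph{generic} means outside the zero set of some nonzero polynomial on $\ft^*$.

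We first recall the nilshadow construction \cite{ag}.

\begin{lem}\label{shadow}
There is a nilpotent Lie algebra $\n\supset\m$ with a semisimple action of $\fl$ such that $\m=[\fl,\n]+[\n,\n]$, $\n/\m=\fa$, and
$$\g=\{(x,y)\in\fl\ltimes\n \mid x\text{ and }y\text{ have the same image in }\fa\}.$$
Finite dimensional $\g$-modules are the same as finite dimensional $\fl\ltimes\n$-modules on which $\fl$ acts semisimply and $\n$ nilpotently.
\end{lem}
\begin{proof}
Let $\mathfrak h$ be a Cartan subalgebra of the centralizer of $\s$ in $\fr$, so that $\fr=\mathfrak h+\m$. On a finite dimensional $\g$-module, the semisimple part of $x\in\mathfrak h$ depends only on the class $\bar x\in\fa$, and does so linearly. This action of $\fa$ commutes with $\s$ and $\mathfrak h$ and is compatible with morphisms and tensor products. So $\fa$ acts on $\g$ by derivations, and every finite dimensional $\g$-module extends to $\fa\ltimes\g$.

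Put $\n=\{x-\bar x\mid x\in\fr\}\subset\fa\ltimes\g$. This ideal is complementary to $\s\oplus\fa$. It kills the simple modules, hence acts nilpotently on all finite dimensional modules, including $\g$. The formula for $\m$ follows from $[\fa,\fr]\subset\m$. Conversely, if $\fl$ acts semisimply and $\n$ nilpotently, then $x=\bar x+(x-\bar x)$ is the Jordan decomposition of $x\in\mathfrak h$.
\end{proof}

Let $V$ be the largest semisimple quotient of the $\g/\m$-module $\m/[\m,\m]$. It maps onto $\m/[\n,\n]$. The kernel is the image of $[\mathfrak h,\mathfrak h]$, so it is a trivial module. Let $\Lambda$ be the group generated by the weights of $V$. Let $L\subset GL(V)$ be the smallest algebraic group whose Lie algebra contains the image of $\fl$. It is connected and reductive, with weight lattice $\Lambda$, and it acts on $\n$. A \emph{word} is a tensor product of copies of $V$ and $V^*$. Every simple $L$-module is a summand of a word.

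Fix a decomposition of $V$ into simple summands. For a summand $W$, the \emph{other factors} are the composition factors of $\m$ with one copy of $W$ omitted. Their weights generate a subgroup $\Lambda_W\subset\Lambda$. Let $L_W$ be the kernel of the action of $L$ on them.

\begin{definition}
The summand $W$ is called isolated if $L_W\ne1$.
\end{definition}

If $W$ is not isolated, then $\Lambda_W=\Lambda$. We denote the isolated summands by $W_i$ and their groups by $L_i$ and $\Lambda_i$. The normal subgroup $L_i$ is generated by a central subgroup and the group of an ideal $\s_i\subset\s$, possibly zero. Write $W_i=W_i^a\ot W_i^b$, where $\s_i$ acts on $W_i^a$ and the complementary ideal of $\fl$ acts on $W_i^b$. By Schur's lemma, $(W_i\ot W_i)^{L_i}$ is either zero or $\omega_i\ot W_i^b\ot W_i^b$, where $\omega_i\in W_i^a\ot W_i^a$ is symmetric or antisymmetric.

\begin{lem}\label{heis}
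We have $\n=\n_0\oplus\w$, where $\w=\bigoplus W_i$ and $\n_0$ consists of the elements fixed by all $L_i$. Moreover $[\n,\n]\subset\n_0$, $[\n_0,\w]=0$, $[W_i,W_j]=0$ for $i\neq j$, and $[\w,\w]$ is central.
\end{lem}
\begin{proof}
Since $L_i$ is normal, it has no invariants in $W_i$. Thus $\n=\n^{L_i}\oplus W_i$. The nontrivial module $W_i$ survives in $\m/[\n,\n]$, so $[\n,\n]\subset\n^{L_i}$. Hence $[\n^{L_i},W_i]\subset W_i\cap[\n,\n]=0$. The last assertion follows from the Jacobi identity.
\end{proof}

Now fix a dominant weight $\lambda_0$, and let $E=\prod\End(S_\lambda)$, the product over dominant $\lambda\in\lambda_0+\Lambda$. For a finite dimensional $L$-module $X$, the space $X\ot E=\prod\Hom(S_\lambda,X\ot S_\lambda)$ is an $E$-bimodule. If $X$ is an $L$-algebra, then $X\ot E$ is the smash product algebra. By \emph{near $\lambda_0$} we mean in a large box of $\lambda_0+\Lambda$ centred at $\lambda_0$.

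\begin{definition}
A local morphism $X\loc Y$ is a family of $\fl$-maps $X\ot S_\lambda\to Y\ot S_\lambda$, given for $\lambda$ near $\lambda_0$. It is constant if it comes from an $L$-map $X\to Y$.
\end{definition}

We also regard a local morphism as a bimodule map $X\ot E\to Y\ot E$ of which only the components near $\lambda_0$ are specified. Local morphisms can be composed and tensored; a tensor product shrinks the box by a bounded amount. Our arguments involve finitely many such operations, and finitely many polynomials which do not depend on $\lambda_0$. So we first take the box large enough, and then take $\lambda_0$ generic.

\section{A Characteristic Map}

In this section $\n$ carries an $L$-stable Lie filtration $\n=F^1\supset\dots\supset F^N=0$. We give $U(\n)$ the induced filtration and put $B=U(\n)/F^NU(\n)$. Its augmentation ideal is $B^+$.

\begin{prop}\label{char}
There is a filtered linear map $\pi:B^+\ot E\to\n$ which commutes with the adjoint action of $\fl\ltimes\n$ and satisfies $\pi(x\ot1)=x$ for $x\in\n$. It depends only on the components within a distance of $\lambda_0$ that is bounded independently of $\lambda_0$.
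\end{prop}
\begin{proof}
We look for a regular function $h\mapsto\ell_h$ on $L$, with values in the filtered maps $B^+\to\n$, such that
\begin{equation}\label{log}
\ell_h(xu-u\,h(x))=[x,\ell_h(u)],\qquad x\in\n,\ u\in B^+.
\end{equation}
This is a finite system of linear equations over the coordinate ring of $L$.

Let $\mathrm{pr}:U(\Lie L\ltimes\n)\to\Lie L\ltimes\n$ be the projection defined by symmetrization. It commutes with the adjoint action, and it is filtered when $\Lie L$ is put in degree zero. Formal functions at $1\in L$ are linear forms on $U(\Lie L)$. So $(u,\xi)\mapsto\mathrm{pr}(u\xi)$ is a formal solution of (\ref{log}), and its value at $1$ is the identity on $\n$. Completion is flat, so there is a regular solution $\ell$ with the same value at $1$. Averaging over the reductive group $L$, we may assume that $\ell$ is equivariant for conjugation.

Regard $\ell$ as a linear function on $A$, through $\fl\to\Lie L$. Let $Tr$ be the trace of $S_{\lambda_0}$, normalized by $Tr(1)=1$. In Sweedler's notation we put
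$$\pi(u\ot\xi)=\sum Tr(\xi^{(2)})\,\ell(\xi^{(1)})(u),\qquad \xi\in A.$$
This multiplies $\ell$ by a conjugation invariant scalar function with value $1$ at $1$. Therefore (\ref{log}), the equivariance and the normalization are all preserved. Equation (\ref{log}) says precisely that $\pi$ commutes with $\ad\n$.

Finally, the entries of $\ell$ are matrix coefficients of some $L$-module $X$. So $\pi(u\ot\xi)$ depends only on the action of $\xi$ on $X\ot S_{\lambda_0}$. As $A$ maps onto every finite product of factors of $E$, this defines $\pi$ on $B^+\ot E$.
\end{proof}

Let $\n'$ be a second filtered nilpotent Lie algebra with an action of $L$ and with $F^N\n'=0$. Define $B'$ in the same way. The induction in the next proof is that of \cite[Section 1]{cprw}.

\begin{theorem}\label{lift}
Let $\Psi:B'\loc B$ be a local isomorphism of filtered algebras. Suppose that $\gr\Psi$ restricts to a constant isomorphism between generating submodules of $\gr\n'$ and $\gr\n$. Then there is an $L$-equivariant filtered Lie algebra isomorphism $\n'\to\n$ which induces $\gr\Psi$.
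\end{theorem}
\begin{proof}
By multiplicativity, $\gr\Psi$ is constant and restricts to an isomorphism $\gr\n'\to\gr\n$. Lift it to an isomorphism of filtered $L$-modules, and use the lift to identify $\n'$ with $\n$. Symmetrization identifies both $B'$ and $B$ with $S(\n)/F^N$. We now have two brackets $\mu,\mu'$ and two products $*,*'$. Also $\Psi=\exp(a)$, where the local endomorphism $a$ raises the filtration.

Say that a map has order $m$ if it raises the filtration by at least $m$. Suppose that $\mu'-\mu$ has order $m$; this holds for $m=1$. The products are universal expressions in the brackets, so $*'-*$ has order $m$. For a bilinear local morphism $\beta$ put
$$\partial_a\beta=\beta\circ(a\ot1)+\beta\circ(1\ot a)-a\circ\beta .$$
Since $\Psi$ is multiplicative, $*'=\exp(\partial_a)*$, that is,
$$*'-*=(1+\tfrac12\partial_a+\cdots)\,\partial_a* .$$
The operator $\partial_a$ raises the order. So $\partial_a*$ has order $m$ and agrees with $*'-*$ modulo order $m+1$. Evaluating at $x\ot y-y\ot x$ for $x,y\in\n$, we get
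$$\mu'(x,y)-\mu(x,y)\equiv[a(x),y]+[x,a(y)]-a(\mu(x,y))$$
in $B^+\ot E$, near $\lambda_0$.

Apply $\pi$ and put $b=\pi\circ a|_\n$. Then $b$ is an $L$-endomorphism of $\n$ which raises the filtration, and $\mu'-\mu\equiv\partial_b\mu$ modulo order $m+1$. After we change the identification of $\n'$ with $\n$ by $\exp(b)$, the difference $\mu'-\mu$ has order $m+1$. After finitely many steps it is zero.
\end{proof}

\section{Localization of a Derived Equivalence}

From now on $\g'$ is a second finite dimensional Lie algebra, whose data carry a prime, and we are given a $k$-linear triangle equivalence $D^b(U)\simeq D^b(U')$. By Rickard's theorem \cite{ri} there is an invertible complex $T$ of $U'$-$U$-bimodules. Both $T$ and its inverse $T^\vee$ are perfect on each side.

We use the following standard facts, in which dimension means Gelfand--Kirillov dimension.
\begin{itemize}
\item[(a)] If a bimodule is finitely generated on one side, its dimension on that side is at least its dimension on the other \cite[Chapter 5]{kl}.
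\item[(b)] Every nonzero ideal of $A$ meets $Z$ \cite[4.2.2]{di}. So a bimodule which is finitely generated on one side and torsion over $A$ on the other is killed by a nonzero element of $Z$.
\item[(c)] The algebra $A$ is free over $Z$ and its central reductions are domains \cite[Chapter 8]{di}. So $A/cA$ is a domain for irreducible $c\in Z$.
\item[(d)] The enveloping algebra $R$ of a $d$-dimensional Lie algebra is an Auslander regular, Cohen--Macaulay maximal order, and its finitely generated modules have finite free resolutions \cite{bj,mr}. Call an $R$-module \emph{small} if its dimension is at most $d-2$. A finitely generated submodule $X\subset\Frac R$ is reflexive if and only if $\Frac R/X$ has no nonzero small submodule.
\end{itemize}

Put $D=\Frac A$ and $R=\gr_MU=U(\fl\ltimes\gr\m)$, where $\m$ is filtered by its lower central series. The Rees ring of $M$ is a quotient of the enveloping algebra of the finite dimensional subalgebra of $\g[t]$ generated by $\g$ and $\m t$. Hence $M$ has the Artin--Rees property.

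It follows that $U\setminus M$ is an Ore set. Indeed, let $u\in U$ and $s\notin M$. Each $R_j/sR_j$ is torsion over $A$, so for every $n$ there is $s_1\notin M$ with $us_1\in sU+M^n$. For large $n$ the Artin--Rees property gives $us_1\in sU+uM$, as required. The other side is symmetric. We obtain a local ring $U_M$ with residue field $D$ and with $\gr U_M=R\ot_AD$.

\begin{prop}\label{local}
After a shift of $T$, we have $T\ot_UU_M\cong U_M$, and the resulting map $U'\to U_M$ extends to an isomorphism $U'_{M'}\cong U_M$. Under this identification the bimodule $\cP=U'U$ is finitely generated on each side.
\end{prop}
\begin{proof}
Let $H$ be a cohomology bimodule of $T\lot_UA$. It is finitely generated on each side. Choose $n$ so that $X=M'^nH$ has $X/M'X$ torsion over $A$. By (b), $X\ot_AS_\lambda=M'(X\ot_AS_\lambda)$ for generic $\lambda$. This module is finite dimensional, so it is zero. By (b) again the trace ideal of $X$ is zero, so $X$ is torsion. Thus $M'$ acts nilpotently on $H\ot_AD$.

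Since $T\lot_UD\neq0$, some layer $Y=M'^jH/M'^{j+1}H$ of some $H$ is not torsion over $A$. By (a) and symmetry, $A$ and $A'$ have the same dimension. So the left and right torsion submodules of any layer $Y$ coincide, and $Y\ot_AD=D'\ot_{A'}Y$. Hence the cohomology of $T\lot_UD$ consists of $U'_{M'}$-modules of finite length. The corresponding statement holds for $T^\vee$.

Let $p\le q$ be the extreme degrees of this cohomology. By right and left exactness, they are also the extreme degrees of $T\lot_UC$ for every nonzero $U_M$-module $C$ of finite length. Define $p'\le q'$ similarly for $T^\vee$. Composing the two functors gives $p+p'=q+q'=0$, so $p=q$. We shift $T$ so that $p=0$. Then $T$ is an equivalence between the modules of finite length, and it sends $D$ to $D'$. It is bijective on endomorphisms, so $T\lot_UD$ has rank one over $D$.

As $U_M$ is local, the perfect complex $T\ot_UU_M$ is now free of rank one in degree zero. A generator $p_0\in H^0(T)$ gives a local homomorphism $U'_{M'}\to U_M$. The complex $T^\vee$ gives one in the other direction. Both composites are inner, because $T$ and $T^\vee$ are inverse. Finally, $\cP$ is the image of $U'p_0U\subset H^0(T)$.
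\end{proof}

In particular $D'=D$, and $R$ and $R'$ are graded subrings of $\gr U_M$.

\begin{prop}\label{exact}
There is an $A'$-$A$-bimodule $P\subset D$ containing $1$, finitely generated and reflexive on each side, such that $R'P=PR$.
\end{prop}
\begin{proof}
We have $\cP\subset s^{-1}U$ for some $s\notin M$, and hence $R'R\subset\bar s^{-1}R$. By symmetry $R'R$ is finitely generated on each side. By (a), $R$ and $R'$ have the same dimension $d$.

Let $\fP$ be the largest right submodule of $\Frac R$ which contains $R'R$ with small quotient. By (d) it lies in $\bar s^{-1}R$, and it is a graded bimodule. By (a) it is contained in the analogous left hull, and by symmetry the two hulls are equal. Let $P=\fP_0$. Tensoring a small $A$-module with $R$ gives a small $R$-module, so $P$ is reflexive on each side.

Let $c\in Z$ be irreducible. The $A/cA$-module $P/Pc$ is torsion free by (d). It has rank one, as we see by reducing a finite free resolution of $P$ modulo $c$. So
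$$R'P/R'Pc=U(\gr\m')\ot P/Pc$$
is torsion free of rank one over the domain $\Omega=U(\gr\m')\ot(A/cA)^{op}$, which has dimension $d-1$.

Suppose that the map $R'P/R'Pc\to\fP/\fP c$ is not injective. Then its image has dimension at most $d-2$ over $\Omega$. Let $P_1\subset P$ be a finite dimensional subspace generating $P$ on each side. For some $e$ we have $\fl'P_1\subset P_1A_{\le e}$, and so
$$R'_{\le n}P_1\subset U(\gr\m')_{\le n}\,P_1A_{\le en}$$
for the Poincar\'e--Birkhoff--Witt filtrations. Thus the image is a small left $R'$-module. As $\fP c$ is reflexive on the left, the image is zero. This is absurd in degree zero.

The map is therefore injective, which means that $\fP/R'P$ has no right $c$-torsion. By (b), each homogeneous component of $\fP/R'P$ is killed by a product of such elements $c$. So $\fP=R'P$, and by symmetry $\fP=PR$.
\end{proof}

Since $A$ and $A'$ are maximal orders, they are the right and left orders of $P$. In particular $Z'=Z$. Put $Q=\{x\in D\mid xP\subset A\}$. The ideals $QP\subset A$ and $PQ\subset A'$ meet $Z$, so $P$ becomes invertible after one central element is inverted. For generic $\lambda$ the module
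$$S'_\lambda=P\ot_AS_\lambda$$
is therefore simple, with the same central character as $S_\lambda$. A finite free resolution of $P$ shows that it also has the same dimension.

\begin{corollary}\label{generic}
On finite dimensional modules with generic composition factors, $T$ is the exact equivalence $C\mapsto\cP\ot_UC$, and it sends $S_\lambda$ to $S'_\lambda$. Moreover:
\begin{itemize}
\item[(i)] If $M$ acts on an extension $C$ of $S_\lambda$ by $S_\nu$ through $\phi:R_1\ot_AS_\lambda\to S_\nu$, then $M'$ acts on $\cP\ot_UC$ through $P\ot\phi$.
\item[(ii)] If ideals $I\subset U$ and $I'\subset U'$ have the same localization, then the modules killed by $I$ correspond to those killed by $I'$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $X$ be a bimodule, finitely generated on each side, with $X\ot_UU_M=0$. By (b) the cohomology of $X\lot_UA$ is killed by a nonzero central element. So $X\lot_US_\lambda=0$ for generic $\lambda$. The complexes $T$ and $\cP$ differ by such bimodules. Likewise $\cP\lot_UA$ and $P$ differ by torsion bimodules. This proves the first assertion.

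The bimodule $(\cP\cap IU_M)/\cP I$ is also of this kind, and $I'\cP\subset\cP\cap IU_M$. Together with the same argument for $T^\vee$, this gives (ii). For (i), let $y\in M'$ and $p\in\cP$. There is $c\in U$, lifting a fixed nonzero element of $Z$, such that $ypc=\sum p_jx_j$ with $p_j\in\cP$ and $x_j\in M$. We apply this identity to $C$ and take symbols.
\end{proof}

\begin{lem}\label{words}
Let $Y$ be a word, and let $Y'$ be the same word in $V'$. There are identifications $Y'\ot D=Y\ot D$, compatible with tensor products, under which $(Y'\ot A')P=P(Y\ot A)$.
\end{lem}
\begin{proof}
The kernel of $R_1\to V\ot A$ consists of the elements killed by all maps $R_1\ot_AS_\lambda\to S_\nu$ with $\lambda$ generic. So the case $Y=V$ follows from $R_1'P=PR_1$.

Put $\mathsf V=V\ot A$ and $\mathsf V^*=\Hom_{A^{op}}(\mathsf V,A)=V^*\ot A$. From $\mathsf V'P=P\mathsf V$ we get $\mathsf V'^*P\subset P\mathsf V^*$ and $P\mathsf V^*Q\subset\mathsf V'^*$. Hence $QP$ kills $P\mathsf V^*/\mathsf V'^*P$. The ideal $QP$ lies in no $cA$ with $c$ irreducible, since otherwise $c^{-1}Q\subset Q$. By (b) and (c), $A/QP$ is small. As $\mathsf V'^*P$ is reflexive, it equals $P\mathsf V^*$. The general case follows by taking tensor products.
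\end{proof}

Let $\tau(\lambda)$ be the highest weight of $S'_\lambda$. The elements of $\fa'\subset Z$ are polynomial functions on $\ft^*$. Their derivatives at $\lambda_0$ in the directions of $\fa^*$ define a linear map $j:\fa'\to\fa$.

\begin{prop}\label{weights}
There is an isomorphism $\fl'\cong\fl$, equal to $j$ on $\fa'$, under which $\tau$ preserves the $\s$-component and $\tau(\lambda+\gamma)=\tau(\lambda)+\gamma$ for $\gamma\in\Lambda$. Under it $V'\cong V$, and $\m'$ and $\m$ have the same composition factors.
\end{prop}
\begin{proof}
Fix a generic $\s$-component and let the $\fa$-component of $\lambda$ vary. The dimension of $S'_\lambda$ is then constant, so the centre of $U(\s')$ takes finitely many values, hence only one. By density and symmetry, $U(\s)$ and $U(\s')$ have the same centre.

We get an isomorphism between the quotients of the weight spaces of $\s$ and $\s'$ by their Weyl groups. It preserves generic integral points, so it is defined over $\mathbb Q$. By Hilbert's irreducibility theorem it lifts to a rational map $\psi$ of the $\rho$-shifted weight spaces. By normality $\psi$ is polynomial, and by symmetry it is an isomorphism.

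Weyl's dimension formula shows that $\psi$ preserves the product of the positive coroots up to a scalar. So it takes each coroot to a multiple of a coroot, and it is linear. It preserves the weight lattices, and coroots are primitive in the dual lattices. Hence $\psi$ is an isomorphism of root systems, which we may take to preserve the positive roots. This gives $\s'\cong\s$, and $\tau$ is now a polynomial automorphism preserving the $\s$-component. In particular $j$ is bijective.

For generic $\lambda$ we have $V\ot S_\lambda=\bigoplus S_{\lambda+\beta}$, the sum over the weights of $V$. By Lemma \ref{words}, $\tau(\lambda+\beta)-\tau(\lambda)$ is a weight $\beta'$ of $V'$. Being a polynomial in $\lambda$, it is constant. Hence $\tau(\lambda+t\beta)=\tau(\lambda)+t\beta'$ for all $t\in k$. Averaging $\beta$ over the Weyl group shows that $\beta'|_{\fa'}=\beta\circ j$. So $\beta'=\beta$ and $V'\cong V$. In the same way $R'_iP=PR_i$ shows that the graded modules $U(\gr\m')$ and $U(\gr\m)$ have the same character. Therefore so do $\m'$ and $\m$.
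\end{proof}

The resulting identification $L'=L$ does not depend on $\lambda_0$. The isolated summands $W_i'\cong W_i$ of the two algebras correspond.

\begin{lem}\label{ideals}
The subspaces $W_i$ and $W_i'$ generate the same ideal of $U_M$.
\end{lem}
\begin{proof}
The ring $U_M/(W_i')$ is a localization of the enveloping algebra of $\g'/(W_i'+[W_i',W_i'])$. Its filtration is separated, and its graded ring $\Gamma$ is a domain. The homogeneous components of $\Gamma$ are filtered by bimodules $X\ot D$, where $X$ has weights in $\Lambda_i$. The Casimir element $C_i\in Z$ of $\s_i$ is central in $\Gamma$.

Suppose that $W_i$ has nonzero image. Taking symbols gives a nonzero bimodule map $W_i\ot D\to\Gamma$. The irreducible components of the support of $X\ot D$ over $Z\ot Z$ consist of the pairs $(\lambda+\beta,\lambda)$, for $\beta$ a weight of $X$. So $W_i$ has a weight in $\Lambda_i$. This forces $\s_i\ne0$, and the highest weight $\mu$ of $W_i^a$ is a nonzero element of the root lattice. In particular $2\mu$ is not a root.

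Let $x\in W_i$ be a highest weight vector. Since $[W_i,W_i]$ is $\s_i$-invariant, $(\ad x)^2\s_i=0$. Hence $(\ad x)^2C_i=2(\mu,\mu)x^2$. So the symbol of $x$ has square zero in $\Gamma$, a contradiction. The other inclusion follows by symmetry.
\end{proof}

Choose highest weight vectors $s'_\lambda\in S'_\lambda$, and identify $S'_\lambda$ with $S_\lambda$ as $\s$-modules by $s'_\lambda\mapsto s_\lambda$. Let $J$ be the augmentation ideal of $U(\n)$, and let $n$ be large. By Lemma \ref{shadow}, the modules of Loewy length at most $n$ with composition factors in our box are the modules over $(U(\n)/J^n)\ot E$ modulo the factors of $E$ outside the box.

The equivalence of Corollary \ref{generic} preserves the dimensions of simple modules, so it comes from an isomorphism of these finite dimensional algebras. By the Wedderburn--Malcev theorem we may take this isomorphism to be the identity on $E$ and to induce our identifications $S'_\lambda=S_\lambda$. Away from the boundary of the box, it is a local isomorphism of algebras
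\begin{equation}\label{Phi}
\Phi:U(\n')/J'^n\loc U(\n)/J^n .
\end{equation}
By Corollary \ref{generic} and Lemma \ref{ideals}, $\Phi$ matches the ideals generated by $\n',\m',\w'$ with those generated by $\n,\m,\w$. On $A$-modules the equivalence is $Z$-linear, and $x\in\n/\m$ acts at $\lambda$ as $x-\lambda(x)$. So on $\n'/\m'$ the map $\Phi$ induces the derivative of $\tau$ at $\lambda$. By Proposition \ref{weights} this is the constant map $j$.

\section{Matrix Coefficients of the Equivalence}

In this section we determine the map induced by $\Phi$ on $\m'/[\n',\n']$. Let $X$ be an $L$-module and $\phi\in\Hom_\fl(X\ot S_\lambda,S_{\lambda+\gamma})$. The expectation value $\langle\phi\rangle\in(X_\gamma)^*$ is defined by
$$\phi(x\ot s_\lambda)=\langle\phi\rangle(x)\,s_{\lambda+\gamma},\qquad x\in X_\gamma.$$
For generic $\lambda$ the map $\phi\mapsto\langle\phi\rangle$ is bijective \cite{prv}. We denote its inverse by $v\mapsto\phi_v$.

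If $Y$ is a word, Lemma \ref{words} turns $\phi:Y\ot S_\lambda\to S_\nu$ into a map $\phi':Y'\ot S'_\lambda\to S'_\nu$. For $u\in Y'\ot A'$ of weight $\gamma$ and $v\in(Y_\gamma)^*$, define $K_{u,v}$ by
$$\phi_v'(u\ot s'_\lambda)=K_{u,v}(\lambda)\,s'_{\lambda+\gamma}.$$
We regard $K_{u,v}$ as a shift operator of degree $\gamma$. The product is $(K_1K_2)(\lambda)=K_1(\lambda+\gamma_2)K_2(\lambda)$, where $\gamma_2$ is the degree of $K_2$, and operators which agree generically are identified. The polynomials on $\ft^*$ form a ring $\cO$ of operators of degree zero. Letting $u$ and $v$ run over bases of $Y'_\gamma$ and $(Y_\gamma)^*$ gives a square matrix $K(Y,\gamma)$.

\begin{lem}\label{product}
Let $u_1,u_2$ have weights $\delta_1,\delta_2$, and let $v_1,v_2$ be forms on weight spaces of weights $\gamma_1,\gamma_2$, where $\delta_1+\delta_2=\gamma_1+\gamma_2$. Put $K=K_{u_1\ot u_2,v_1\ot v_2}$. Then $K=0$ unless $\delta_2\le\gamma_2$, and $K=K_{u_1,v_1}K_{u_2,v_2}$ if $\delta_2=\gamma_2$. If $\delta_2=\gamma_2-\alpha$ for a simple root $\alpha$ with Chevalley generators $e,f$, then
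\begin{equation}\label{sl2}
\langle\lambda+\gamma_2,\alpha^\vee\rangle\,K(\lambda)=\bigl(K_{u_1,v_1f}K_{u_2,v_2e}-K_{fu_1,v_1}K_{eu_2,v_2}\bigr)(\lambda).
\end{equation}
\end{lem}
\begin{proof}
Write $\phi_{v_1\ot v_2}=\sum\phi^\kappa$, where $\phi^\kappa$ factors through the $S_\kappa$-isotypic part of $Y_2\ot S_\lambda$. A vector of weight $\lambda+\delta$ meets that part only if $\kappa\ge\lambda+\delta$. When $\kappa=\lambda+\delta$, expectation values multiply. Taking $\kappa$ maximal with $\phi^\kappa\ne0$, we find that all terms have $\kappa\le\kappa_0=\lambda+\gamma_2$, and that $\phi^{\kappa_0}=\phi_{v_1}(1\ot\phi_{v_2})$. The same weight argument for $\fl'$ now gives the first two assertions.

Put $m=\langle\kappa_0,\alpha^\vee\rangle$, and let $x_1,x_2$ have weights $\gamma_1+\alpha$ and $\gamma_2-\alpha$. Then
$$\phi_{v_2}(x_2\ot s_\lambda)=m^{-1}v_2(ex_2)\,fs_{\kappa_0},\qquad \phi_{v_1}(x_1\ot fs_{\kappa_0})=-v_1(fx_1)\,s_{\kappa_0+\gamma_1}.$$
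Since $v_1\ot v_2$ vanishes on $x_1\ot x_2$, we get $\phi^{\kappa_0-\alpha}=m^{-1}\phi_{v_1f}(1\ot\phi_{v_2e})$. This contributes the first term of (\ref{sl2}). The two displayed formulas, applied to $\fl'$, show that $\phi^{\kappa_0}$ contributes the second.
\end{proof}

\begin{prop}\label{poly}
For every word $Y$, the matrix $K(Y,0)$ is an invertible matrix over $\cO$.
\end{prop}
\begin{proof}
The bimodule maps $\phi:Y\ot A\to A$ form a free $Z$-module of rank $\dim Y_0$. Each induces maps $Y\ot S_\lambda\to S_\lambda$, and $\phi\mapsto\langle\phi\rangle$ is given by a square matrix $\Pi$ over $\cO$. By \cite{prv}, up to a nonzero scalar,
$$\det\Pi=\prod_{\alpha>0}\prod_{n\ge1}\bigl(\langle\lambda+\rho,\alpha^\vee\rangle-n\bigr)^{\dim Y_{n\alpha}}.$$
By Lemma \ref{words}, these bimodule maps are the same as the bimodule maps $Y'\ot A'\to A'$. The same is true of the bimodule maps $\psi:A\to Y\ot A$. So we have a second matrix $\Pi'$, with the same determinant up to a scalar, and $K(Y,0)=\Pi'\Pi^{-1}$.

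Let $\lambda$ be a very general point of the hyperplane $\langle\lambda+\rho,\alpha^\vee\rangle=n$. The annihilator of the simple module of highest weight $\lambda$ is then the unique maximal ideal with that central character. So $\Pi(\lambda)\phi=0$ if and only if the image of $\phi$ in the central reduction is a proper ideal. Taking $\fl$-invariants, this holds if and only if $\phi\psi\in Z$ vanishes at $\lambda$ for every $\psi$. Hence $\Pi(\lambda)$ and $\Pi'(\lambda)$ have the same kernel.

This description of the kernel depends only on the central character, so to bound its dimension we may take $\alpha$ simple. Then every $\langle\phi\rangle$ vanishes on $f_\alpha^nY_{n\alpha}$, and the kernel has dimension at least $\dim Y_{n\alpha}$.

Work over the local ring of the hyperplane, and choose a basis adapted to the common kernel. In both $\Pi$ and $\Pi'$, divide the columns belonging to the kernel by the equation of the hyperplane. By the determinant formula both matrices become invertible. So $\Pi'\Pi^{-1}$ has no poles, and its determinant is a nonzero constant.
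\end{proof}

\begin{corollary}\label{units}
For each $\gamma\in\Lambda$ there is an invertible operator $K_\gamma$ of degree $\gamma$ such that every $K(Y,\gamma)$ is $K_\gamma$ times an invertible matrix over $\cO$. There is an alternating bicharacter $q$ of $\Lambda$ with $K_\gamma K_\delta=q(\gamma,\delta)K_\delta K_\gamma$.
\end{corollary}
\begin{proof}
Let $\mathcal R$ be the graded ring generated by $\cO$ and the entries of all $K(Y,\gamma)$. By Lemma \ref{product} and Proposition \ref{poly}, $\mathcal R_0=\cO$.

Let $K_i$ and $K_l^*$ be the entries of $K(Y,\gamma)$ and $K(Y^*,-\gamma)$. The products $K_l^*K_i$ form a diagonal block of the block triangular matrix $K(Y^*\ot Y,0)$. This block is therefore invertible over $\cO$. By unique factorization $K_l^*K_i=p_lq_i$, where $(p_l)$ and $(q_i)$ are invertible matrices over $\cO$. Choose $r_i\in\cO$ with $\sum q_ir_i=1$, and put $K_\gamma=\sum K_ir_i$. Then $K_\gamma$ is a unit of $\mathcal R$, and $K_i=K_\gamma q_i$. Since the units of $\mathcal R_0$ are scalars, $K_\gamma$ is unique up to a scalar, and the last assertion follows.
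\end{proof}

We now use the fact that $\m'$ acts locally nilpotently on $U'$.

\begin{lem}\label{nilp}
Let $W$ be a simple summand of $V$, and let $\gamma$ or $-\gamma$ be a weight of one of the other factors. There are a nonzero $K\in K_\gamma\cO$ and an integer $n$ such that $(\ad K_{y,v})^nK=0$ for all $\beta$, all $y\in V'_\beta$ and all $v\in(W_\beta)^*$.
\end{lem}
\begin{proof}
The algebra $U(\fl\ltimes W)=S(W)\ot A$ is a quotient of $R$. Let $X$ be one of the other factors. By the Poincar\'e--Birkhoff--Witt theorem, the bimodule $X\ot S(W)\ot A$, in which $W$ commutes with $X$, is a subquotient $I_1/I_2$ of $R$. The $R'$-bimodule
$$\mathcal L=(I_1D\cap R')/(I_2D\cap R')$$
spans $X\ot S(W)\ot D$, and $\gr\m'$ acts on it locally nilpotently by commutators. Since $\mathcal L$ is finitely generated, we get a bimodule with the same properties for $X^*$ by taking the right $R'$-linear maps from $\mathcal L$ to the image of $R'$ in $S(W)\ot D$. So we may assume that $\gamma$ is a weight of $X$.

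Write $X$ as a summand of a word $Y$, with projection $p$. Take $0\ne v_0\in(X_\gamma)^*$ and $y_0\in Y'_\gamma$ with $K_{y_0,v_0}\ne0$. By (b) there is $0\ne c\in Z$ such that $u=p(y_0)c$ lies in both $\mathcal L$ and $Y'\ot A'$. Put $K=K_{u,v_0}=K_{y_0,v_0}\,c$. For large $n$ and all $y\in V'$ we have
$$\sum_i(-1)^i\binom ni y^{n-i}uy^i=0\qquad\text{in } X\ot S^n(W)\ot D.$$
Apply the intertwiner with expectation value $v_0\ot v^n$. On the $i$th term this form pulls back to $v^{\ot(n-i)}\ot v_0\ot v^{\ot i}$. Lemma \ref{product} gives the result.
\end{proof}

\begin{lem}\label{invariant}
Let $\beta$ be a weight of $W$. For $y\in V'_\beta$ and $v\in(W_\beta)^*$ write $K_{y,v}=K_\beta\,p_{y,v}$ with $p_{y,v}\in\cO$. Then for all $\gamma\in\Lambda_W$ we have $p_{y,v}(\lambda+\gamma)=p_{y,v}(\lambda)$ and $q(\beta,\gamma)=1$.
\end{lem}
\begin{proof}
We may assume that $\gamma$ is a weight of one of the other factors. Let $K$ and $K^*$ be the operators of Lemma \ref{nilp} for $\gamma$ and $-\gamma$. Fix a generic $\lambda$ and put $H=K_{y,v}$. For $(y,v)$ in a dense open set and $0\le t\le2n$, define
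$$h_t=\prod_{i<t}\frac{H(\lambda+i\beta)}{H(\lambda+\gamma+i\beta)},$$
$$\kappa(t)=K(\lambda+t\beta)\,h_t,\qquad \kappa^*(t)=K^*(\lambda+\gamma+t\beta)\,h_t^{-1}.$$
Lemma \ref{nilp} says that the $n$th differences of $\kappa$ and $\kappa^*$ vanish. So both are polynomials of degree less than $n$. Their product is a nonzero polynomial which does not depend on $(y,v)$, and it has only finitely many monic divisors. Hence $h_1$ takes finitely many values on an irreducible variety, and so it does not depend on $(y,v)$.

The families $(p_{y,v}(\lambda+\gamma))$ and $(p_{y,v}(\lambda))$ are thus proportional. By Corollary \ref{units} each generates the unit ideal, so the ratio is a constant. Comparing leading terms, it is $1$. Now write $K=K_\gamma p$. The identity $(\ad H)^nK=0$ becomes $(\ad K_\beta)^nK=0$, and the leading term of $p$ gives $(q(\beta,\gamma)-1)^n=0$.
\end{proof}

Define a local isomorphism $G:V'\loc V$ by $\phi'=\phi\circ G$. By Corollary \ref{generic}(i), $G$ and $\Phi$ induce the same map on $\m'/[\n',\n']$.

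Let $E_i\subset E$ consist of the families $(a_\lambda)$ such that $a_\lambda$ acts only on the tensor factor of $S_\lambda$ belonging to $\s_i$, and depends only on $\lambda$ modulo $\Lambda_i$. If $L_i$ acts trivially on $X$, then $E_i$ commutes with $X$ in the bimodule $X\ot E$. In particular $E_i$ commutes with $\n_0$ and with $\n_0'$.

\begin{theorem}\label{rigid}
The vectors $s'_\lambda$ near $\lambda_0$ can be chosen so that the following hold.
\begin{itemize}
\item[(i)] $G$ maps $W_i'$ to $W_i$ and induces a constant map $V'/\w'\to V/\w$.
\item[(ii)] The $W_i$-component of $G$ has coefficients in $E_i$. On $W_i'\cong W_i^a\ot W_i^b$ it has the form $G_i\ot\mathrm{id}$.
\item[(iii)] The function $K_\gamma$ is constant whenever $\gamma$ lies in every $\Lambda_W$.
\end{itemize}
\end{theorem}
\begin{proof}
The weights of a summand lie in $\Lambda_W$ for every other summand $W$. So Lemma \ref{invariant} shows that $q=\prod q_W$, where $q_W$ is an alternating bicharacter of $\Lambda/\Lambda_W$. Choose bicharacters $\epsilon_W$ of $\Lambda/\Lambda_W$ with $\epsilon_W(\gamma,\delta)/\epsilon_W(\delta,\gamma)=q_W(\gamma,\delta)$. The shift operators
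$$\lambda\mapsto\prod_W\epsilon_W(\gamma,\lambda-\lambda_0)$$
satisfy the same commutation relations as the $K_\gamma$. We can therefore rescale the $s'_\lambda$ in the box so that they equal the $K_\gamma$ up to scalars. This gives (iii).

Define $g(\lambda):V'\to V$ by $K_{y,v}(\lambda)=v(g(\lambda)y)$. It preserves weights. By Lemma \ref{invariant} its $W$-component depends only on $\lambda$ modulo $\Lambda_W$. By Lemma \ref{ideals} it maps $W_i'$ to $W_i$.

Let $\alpha$ be a simple root of $L$ which belongs to no $\s_i$. It lies in every $\Lambda_W$. Apply (\ref{sl2}) to $V\ot V$ and divide by $K_{\gamma_1+\gamma_2}(\lambda)$. The right side is invariant under translation by $\alpha$. By Corollary \ref{units}, the left side is a polynomial divisible by $\langle\lambda+\gamma_2,\alpha^\vee\rangle$. So both sides vanish, that is,
$$fg(\lambda+\beta)\ot eg(\lambda)=g(\lambda+\beta)f\ot g(\lambda)e\qquad\text{on }V'\ot V'_{\beta-\alpha}.$$
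It follows that $fg(\lambda)=c(\lambda)^{-1}g(\lambda)f$ for a scalar $c(\lambda)$. In an $\mathfrak{sl}_2$-triple $e$ is determined by $h$ and $f$, so also $eg(\lambda)=c(\lambda)g(\lambda)e$. The displayed identity now gives $c(\lambda+\beta)=c(\lambda)$ whenever $eV_{\beta-\alpha}\ne0$.

Choose a summand $W$ on which $e\neq0$. Then $c$ is invariant under $\Lambda_W$, and every weight of $W$ is congruent modulo $\Lambda_W$ to such a $\beta$. So $c$ is constant. Rescaling the $s'_\lambda$ by a character of $\Lambda$, we make $c=1$ for all these roots $\alpha$ at once.

Now $g(\lambda)$ commutes with $\ft$ and with every simple factor of $\s$ outside the $\s_i$. Modulo $\w$ it is independent of $\lambda$, and the $\s_i$ act trivially there. This gives (i). Intertwiners for $\fl$ are tensor products of intertwiners for $\s_i$ and for the complementary ideal. So (ii) follows from the same properties of $g(\lambda)$ and Schur's lemma.
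\end{proof}

\section{The Derived Isomorphism Problem}

The maps $G_i$ need not be known explicitly, because we can remove them by an automorphism. Put $\fc=[\w,\w]$. Let $I_0\subset I_1\subset\bigwedge^2\w\subset\w\ot\w$ be the inverse images of $0$ and of $\fc\cap[\n_0,\n_0]$ under the multiplication of $U(\n)$.

\begin{lem}\label{relations}
The local isomorphism $G\ot G$ maps $I_0'$ onto $I_0$ and $I_1'$ onto $I_1$.
\end{lem}
\begin{proof}
We compute modulo $J^n$ and the ideal generated by $\w\n_0$ and $\w^3$. By Lemma \ref{heis}, the quotient of $U(\n)$ by the latter ideal is
$$U(\n_0)/\fc\,\n_0U(\n_0)\ \oplus\ \w\ \oplus\ S^2(\w).$$
The kernel of the map from $\w\ot\w$ to this quotient is $I_0$. The inverse image of $\n_0^2U(\n_0)$ is $I_1$.

Since $\Phi$ matches the ideals generated by $\w'$ and $\w$, we have $\Phi(x)-G(x)\in\w J\ot E$ for $x\in\w'$. Hence $\Phi(xy)\equiv G(x)G(y)$ for $x,y\in\w'$, and $I_0'$ is mapped into $I_0$.

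For $t\in\n_0'$, write $\Phi(t)=t^0+\eta(t)$ modulo $\w J\ot E$, with $t^0\in\n_0U(\n_0)\ot E$ and $\eta(t)\in\w\ot E$. Then
$$\Phi([t,t_1])\equiv[t^0,t_1^0]+[\eta(t),\eta(t_1)].$$
We claim that the last term vanishes. The space $\n_0'$ is spanned by $\m'\cap\n_0'$ and $\fl$-invariant elements. So we may assume that $t$ is invariant or that $t_1\in\m'$. Write $\eta(t_1)=\sum G(x_l)a_l$ with $x_l\in\w'$ and $a_l\in E$. In the first case $t$ commutes with all of $E$. In the second case we may take each $a_l$ in some $E_i$, by Theorem \ref{rigid}(ii). In both cases $t$ commutes with $\sum x_la_l$, and applying $\Phi$ proves the claim.

So $I_1'$ is mapped into $I_1$. The same argument applies to $\Phi^{-1}$.
\end{proof}

\begin{lem}\label{scalars}
There is an isomorphism of $L$-modules $\sigma:\w'\to\w$ such that $G\ot G-\sigma\ot\sigma$ maps $I_1'$ into $I_0$.
\end{lem}
\begin{proof}
Identify $W_i'$ with $W_i$. We have
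$$\textstyle\bigwedge^2W_i=(\bigwedge^2W_i^a\ot S^2W_i^b)\oplus(S^2W_i^a\ot\bigwedge^2W_i^b).$$
If this module has nonzero $L_i$-invariants, write the summand containing them as $(k\omega_i\oplus X_i)\ot Y_i$, where $X_i$ has no $\s_i$-invariants. The invariants are then $\omega_i\ot Y_i$. By Lemma \ref{heis}, both $I_0$ and $I_0'$ contain the $L$-stable complement of $\bigoplus\omega_i\ot Y_i$ in $\bigwedge^2\w$. We shall take $\sigma$ to be a scalar on each $W_i$. By Lemma \ref{relations} it then suffices to consider elements $\sum\omega_i\ot y_i$ of $I_1'$.

If $[W_i,W_i]=0$, the $i$th component is mapped into $I_0$ by both maps. In this case, and also when $y_i$ is always zero, we take $\sigma=1$ on $W_i$.

In the remaining case, $I_0$ meets $(k\omega_i\oplus X_i)\ot Y_i$ in $X_i\ot Y_i\oplus\omega_i\ot Y_i^0$, where $Y_i^0\ne Y_i$. By Theorem \ref{rigid}(ii), $G\ot G$ acts on $W_i\ot W_i$ as $(G_i\ot G_i)\ot\mathrm{id}$. Applying Lemma \ref{relations} to $I_0'$ and reducing modulo $Y_i^0$, we see that $G_i\ot G_i$ preserves $X_i$. Applying it to $I_1'$, we see that $G_i\ot G_i$ maps $\omega_i$ to $c_i(\lambda)\omega_i$ modulo $X_i$, for a nonzero scalar $c_i(\lambda)$.

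The functions $c_i$ and $c_i^{-1}$ are matrix coefficients of $K(V\ot V,\gamma)$ and of its inverse, where $\gamma$ is a weight of $\omega_i\ot Y_i$. This weight lies in every $\Lambda_W$. By Corollary \ref{units} and Theorem \ref{rigid}(iii), both functions are polynomial. So $c_i$ is constant near $\lambda_0$, and we take $\sigma=\sqrt{c_i}$ on $W_i$.
\end{proof}

\begin{theorem}\label{main}
Let $\g$ and $\g'$ be finite dimensional Lie algebras over an algebraically closed field $k$ of characteristic zero. If the bounded derived categories of $U(\g)$-modules and $U(\g')$-modules are equivalent as $k$-linear triangulated categories, then $\g\cong\g'$.
\end{theorem}
\begin{proof}
Put $p=3\dim\n+4$. Give $\n$ the smallest Lie filtration with $\n\subset F^2$, $\m\subset F^3$ and $\w\subset F^p$. By Lemma \ref{heis}, $F^{2p+1}\n=0$. The Lie algebra $\gr\n$ is generated by
$$\n/\m,\qquad \m/([\n,\n]+\w),\qquad \w$$
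in degrees $2$, $3$ and $p$. Let $B=U(\n)/F^{2p+1}$, and do the same for $\n'$. The filtration of $U(\n)$ is given by products of the ideals generated by $\n$, $\m$ and $\w$. So (\ref{Phi}) induces a filtered local isomorphism $\Phi:B'\loc B$. On the three generating modules, $\gr\Phi$ is respectively $j$, a constant map, and $G$.

Let $\theta=\sigma G^{-1}:\w\loc\w$. Choose an $L$-stable decomposition $\n_0=\n_1\oplus\fc_1$ with $[\n_0,\n_0]\subset\n_1$ and $\fc=(\fc\cap[\n_0,\n_0])\oplus\fc_1$. By Lemma \ref{heis}, $U(\n)$ is generated by $U(\n_1)$ and $\w$, subject to three kinds of relations:
\begin{itemize}
\item[(1)] $[\n_1,\w]=0$;
\item[(2)] each element of $I_1$ equals its product in $\n_1$;
\item[(3)] $[\w,[\w,\w]]=0$.
\end{itemize}
Extend $\theta$ by the identity on $\n_1$. It preserves (1), because its coefficients lie in the $E_i$. It preserves (2), because $\theta\ot\theta-1$ maps $I_1$ into $I_0$ by Lemmas \ref{relations} and \ref{scalars}. It preserves (3), because $\w^3=0$ in $B$. The same holds for $\theta^{-1}$. So $\theta$ extends to a filtered local automorphism of the algebra $B$.

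Now $\gr(\theta\Phi)$ is constant on all three generating modules. By Theorem \ref{lift} there is a Lie algebra isomorphism $\n'\to\n$ which is equivariant for $\fl'\cong\fl$ and induces $j$ on $\n'/\m'=\fa'$. The isomorphism $\fl'\cong\fl$ is also equal to $j$ on $\fa'$. By Lemma \ref{shadow}, the resulting isomorphism $\fl'\ltimes\n'\to\fl\ltimes\n$ maps $\g'$ onto $\g$.
\end{proof}

Extending scalars in the tilting complex gives the following statement over other fields. We do not know whether the extension in it can be omitted.

\begin{corollary}
Two finite dimensional Lie algebras over a field of characteristic zero whose enveloping algebras are derived equivalent become isomorphic over a finite extension of that field.
\end{corollary}

\end{document}
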